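# The large-degree growth conjecture for toric Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bershadsky, Cecotti, Ooguri and Vafa predicted that the genus $g$, degree $d$ Gromov–Witten invariants of a Calabi–Yau threefold grow like $d^{2g-3}(\log d)^{2g-2}e^{sd}$, with $s$ independent of $g$. We prove this, with the exact constant, for every smooth semi-projective toric Calabi–Yau threefold containing a compact divisor, in every genus and for every polarization. We also determine the exact domain of convergence of the Gromov–Witten potentials in the Kähler cone.

## 1. Introduction

### The problem and previous results

Extending a genus-zero computation of [CDGP], Bershadsky, Cecotti, Ooguri and Vafa [BCOV, (7.8)] predicted that
$$N_{g,d}\sim a_g\,d^{2g-3}(\log d)^{2g-2}e^{sd}\qquad(d\to\infty),\tag{1}$$
where $s$ is the value of the Kähler parameter at the conifold point. Klemm and Zaslow [KZ] studied this prediction for local threefolds. It is supported by physical arguments and numerical work [CSV, AKP], and [AKP] derives $a_g$ for the one-parameter hypergeometric models. Doran and Kerr [DK] related the genus-zero exponential rate for local surfaces to a regulator period.

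The closest theorems are the following.

- The toric potentials converge in some neighbourhood of the large radius limit [CI1, FLZ]; see also [Ir].
- The conifold gap holds for local $\mathbb P^2$ [Br] (the pole order was bounded in [CI2]), for one-node degenerations of toric mirror curves [CCFZ], and for the quintic [CGYZ].
- The analogous growth problem for the Fano surface $\mathbb P^2$, which has a different answer, is solved in [GTX].

The gap theorems are local statements in the conifold polarization. They do not show that the conifold is the singularity closest to large radius in flat coordinates, which is what (1) requires. I know of no earlier proof of (1) in all genera for any Calabi–Yau threefold with a compact divisor, including local $\mathbb P^2$. This paper settles the toric case. Compact threefolds are not treated.

### Results

Let $\Delta\subset\mathbb R^2$ be a convex lattice polygon, let $A=\Delta\cap\mathbb Z^2$, and assume that the set $A^\circ$ of interior lattice points is nonempty. A regular unimodular triangulation $T$ of $\Delta$ defines a smooth semi-projective toric Calabi–Yau threefold $X$, with
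$$H_2(X,\mathbb Z)=\Big\{\beta\in\mathbb Z^A:\ \sum\beta_\alpha=0,\ \sum\beta_\alpha\alpha=0\Big\}.$$
For $c\in\mathbb R^A$ put $\langle c,\beta\rangle=-\sum c_\alpha\beta_\alpha$. Let $K\subset\mathbb R^A$ be the open cone of vectors whose piecewise linear extension over $T$ is concave and bends along every interior edge. Modulo affine functions, $K$ is the Kähler cone.

Let $N_{g,\beta}$ be the Gromov–Witten invariants of $X$, defined by localization for the Calabi–Yau subtorus. They do not depend on the weights [LLLZ]. Write $w^\beta=\prod w_\alpha^{\beta_\alpha}$ and
$$F_g(w)=\sum_{\beta\ne0}N_{g,\beta}w^\beta,\qquad \epsilon_\alpha=(-1)^{\alpha_1\alpha_2}.$$

Let $\mathcal P$ be the set of Laurent polynomials $P=\sum_{\alpha\in A}a_\alpha Z^\alpha$ with Newton polygon $\Delta$. The *amoeba* $\mathcal A_P$ is the image of the curve $C_P=\{P=0\}\subset(\mathbb C^*)^2$ under $\operatorname{Log}Z=(\log|Z_1|,\log|Z_2|)$. The *Ronkin function* $R_P(\xi)$ is the mean of $\log|P|$ over the torus $\operatorname{Log}^{-1}(\xi)$. Put
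$$c_\alpha(P)=\inf_{\xi\in\mathbb R^2}\big(R_P(\xi)-\alpha\cdot\xi\big).$$
We call $H\in\mathcal P$ *Harnack* if it is real, $c(H)\in K$, and its amoeba has the maximal area $\pi^2\operatorname{Area}\Delta$. A polynomial is *smooth* if its curve is. Define
$$\Omega=\{c(H):H\text{ is smooth and Harnack}\}\subset K.$$

**Theorem A.** For each $\omega\in K$ there is $s_c>0$ such that $s\omega\in\Omega$ if and only if $s>s_c$. For every $g\ge0$, the series $\sum_\beta|N_{g,\beta}|e^{-s\langle\omega,\beta\rangle}$ converges for $s>s_c$ and diverges for $s<s_c$.

Thus, inside the Kähler cone, the domain of convergence is $\Omega$ in every genus.

As $s\downarrow s_c$, some ovals of the Harnack curve shrink to points. They are indexed by a nonempty set $I\subset A^\circ$. Formula (10) below attaches to each $\alpha\in I$ a number $\nu_\alpha>0$, independent of $g$.

**Theorem B.** Let $\omega\in K$ satisfy $\langle\omega,H_2(X,\mathbb Z)\rangle=\mathbb Z$. For every $g\ge0$, as $d\to\infty$,
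$$\sum_{\langle\omega,\beta\rangle=d}\epsilon^\beta N_{g,\beta}\ \sim\ \frac{(2g-1)B_{2g}}{(2g)!}\,S_g\;d^{2g-3}(\log d)^{2g-2}e^{s_cd},\qquad S_g=\sum_{\alpha\in I}(2\pi\nu_\alpha)^{2-2g},$$
where $B_{2g}$ is the Bernoulli number. The same formula holds for the Gopakumar–Vafa invariants.

**Corollary C.** For local $\mathbb P^2$ and every $g\ge 0$,
$$(-1)^dN_{g,d}\sim\frac{(2g-1)B_{2g}}{(2g)!}\Big(\frac3{2\pi}\Big)^{2g-2}d^{2g-3}(\log d)^{2g-2}e^{s_cd}.$$
Here $s_c=9\,\mathrm m(1+Z_1+Z_2)=2.90759\ldots$, and $\mathrm m$ is the logarithmic Mahler measure.

### Method

We use the idea behind Yu's proof of the open crepant transformation conjecture [Yu]. One reads the enumerative data from local roots of the mirror curve equation, places the curves in a global family, and continues the roots while controlling their monodromy. Yu continues from one large radius point to another. We continue from large radius to the first singular curve.

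The new ingredient is an a priori estimate: among all curves with given $c(P)$, the Harnack curve has the largest amoeba (Theorem 3.2). This keeps the continuation under control for all complex phases at once. The use of the $c_\alpha$ as coordinates on real Harnack curves comes from Kenyon and Okounkov [KO]; see also [Ol].

## 2. Known results that we use

### Amoebas

Let $h_\Delta$ be the support function of $\Delta$, and put $\varphi_c(\xi)=\max_\alpha(c_\alpha+\alpha\cdot\xi)$. Write $\operatorname{MA}$ for the Monge–Ampère measure of a convex function. The following facts are from [PR], together with Mahler's inequality and the continuity of Mahler measure [Bo].

**(A1)** $R_P(\xi)$ is convex in $\xi$ and continuous in $(P,\xi)$. For a constant $C_\Delta$,
$$\max_\alpha(\log|a_\alpha|+\alpha\cdot\xi)-C_\Delta\le R_P(\xi)\le\log\sum_\alpha|a_\alpha|e^{\alpha\cdot\xi}.$$
In particular $R_P-h_\Delta$ is bounded.

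**(A2)** Let $E_\alpha(P)$ be the interior of $\{\xi: R_P(\xi)=c_\alpha(P)+\alpha\cdot\xi\}$. The nonempty $E_\alpha(P)$ are the components of $\mathbb R^2\setminus\mathcal A_P$. So $\varphi_{c(P)}\le R_P$, with equality off the amoeba. On a torus over $E_\alpha(P)$, the function $P/Z^\alpha$ has a continuous logarithm. The exponential $\Phi_\alpha(P)$ of its mean is holomorphic on the open set $\{P:E_\alpha(P)\neq\emptyset\}$, and $\log|\Phi_\alpha|=c_\alpha$.

**(A3)** $\operatorname{MA}(R_P)$ has total mass $\operatorname{Area}\Delta$, is supported on $\mathcal A_P$, and is at least $\pi^{-2}\mathrm{Leb}$ there.

**(A4)** If $\alpha$ lies on a side of $\Delta$, then $c_\alpha$, $\Phi_\alpha$ and the nonemptiness of $E_\alpha$ are the same for $P$ as for its one-variable truncation to that side.

Call $P$ *full* if every $E_\alpha(P)$ is nonempty. By (A1), (A4) and Jensen's formula, $c:\mathcal P\to\mathbb R^A$ is continuous.

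If $c(P)\in K$, the roots of each truncation have distinct moduli. Then $E_\alpha(P)\ne\emptyset$ for all $\alpha\notin A^\circ$, and the closure of $C_P$ is transverse to the toric boundary. The roots are, up to sign, the ratios of consecutive $\Phi_\alpha$ along the side. Hence the boundary $\Phi_\alpha$ determine the boundary coefficients holomorphically.

The group $G=(S^1)^3$ acts by $a_\alpha\mapsto g_0g_1^{\alpha_1}g_2^{\alpha_2}a_\alpha$. It preserves $R_P$, and it preserves $\Phi^\beta$ for $\beta\in H_2(X,\mathbb Z)$.

### Harnack curves

By (A3), maximal area is equivalent to $\operatorname{MA}(R_P)\le\pi^{-2}\mathrm{Leb}$. This condition passes to limits in $\mathcal P$, by weak continuity of $\operatorname{MA}$. We use the following from [Mi1, MR, PR]; see also [KO].

**(H1)** If $c(P)\in K$ and $\mathcal A_P$ has maximal area, then $P$ is a $G$-translate of a Harnack polynomial.

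**(H2)** For Harnack $H$, the curve $C_H$ is irreducible and $\operatorname{Log}$ is at most two-to-one on it. The interior of $\mathcal A_H$ is connected. Over it, the normalization consists of two smooth sheets $Z=\exp(\xi\pm i\vartheta(\xi))$, and $\nabla R_H=\pi^{-1}(\vartheta_2,-\vartheta_1)+\mathrm{const}$. The function $R_H$ is $C^1$ on $\mathbb R^2$.

**(H3)** The singularities of $C_H$ are isolated real nodes. Its compact ovals map homeomorphically onto the boundaries of the nonempty $E_\alpha(H)$, $\alpha\in A^\circ$. The numbers of ovals and nodes add up to $|A^\circ|$, so $H$ is smooth if and only if it is full. A real polynomial close to $H$, with a small oval near each node of $H$, is smooth and Harnack.

### Large radius

Let $K_r$ be the convex set of $c$ having degree greater than $r$ on every compact toric curve. For $c\in K_r$, each term of $\varphi_c$ somewhere exceeds all the others by a margin tending to infinity with $r$. The following standard facts hold when $\log|a|\in K_r$ and $r$ is large [PR, Mi1, Mi2, FLZ].

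**(L1)** $P$ is full. The difference $\log\Phi-\log a$ and its first derivatives in $\log a$ tend to zero uniformly as $r\to\infty$. In particular $\Phi$ is injective on this region. The substitution $w=\Phi(P)$ is the mirror map.

**(L2)** $C_P$ is smooth. For each edge $e=[\alpha,\alpha']$ of $T$, choose monomial coordinates $(Y_1,Y_2)$, related to $Z$ by $SL_2(\mathbb Z)$, with $Y_2=Z^{\alpha'-\alpha}$. The curve contains a tube $Y_2=\kappa_e(Y_1)$, where $\kappa_e$ is the root of $P$ close to $-a_\alpha/a_{\alpha'}$. Circles $\gamma_e=\{|Y_1|=\mathrm{const}\}$ in these tubes cut $C_P$ into pairs of pants and punctured discs.

**(L3)** If $P$ is real with signs $\epsilon_\alpha$, it is Harnack. Its oval $O_\alpha$ over $\partial E_\alpha$ crosses $\gamma_e$ once if $\alpha\in e$, and misses it otherwise.

The $\kappa_e$ are the roots that encode disk invariants in [FLT, Yu]. Consider the form
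$$\eta=\log|Z_2|\,d\arg Z_1-\log|Z_1|\,d\arg Z_2,$$
which is $SL_2(\mathbb Z)$-invariant and closed on $C_P$. Jensen's formula in $Y_2$ gives
$$c_\alpha-c_{\alpha'}=\operatorname{mean}\log|\kappa_e|=\frac1{2\pi}\int_{\gamma_e}\eta .$$

By (L2), the $\gamma_e$ span a subspace $\Lambda\subset H_1(C_P,\mathbb R)$ of dimension $|A|-1$, with $\Lambda^\perp=\Lambda$ for the intersection form. So there is an isomorphism $n\mapsto\gamma(n)$ from $\{n\in\mathbb R^A:\sum n_\alpha=0\}$ onto $\Lambda$ such that, identically in $P$,
$$\int_{\gamma(n)}\eta=2\pi\,n\cdot c(P).\tag{2}$$
The graph of $T$ stays connected when $\alpha\in A^\circ$ is removed. Hence (L3) gives
$$\gamma(n)\cdot O_\alpha=\pm n_\alpha.\tag{3}$$

### The remodeling theorem

Choose lattice coordinates adapted to a boundary edge of $T$. For $f\in\mathbb Z$ put $x=\log Z_1+f\log Z_2$ and $y=\log Z_2$. Call $f$ *admissible* for a smooth curve if $dx$ has a pole at every puncture and only simple zeros. The function $d\log Z_1/d\log Z_2$ is nonconstant, so all but finitely many $f$ are admissible for a given curve.

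Let $W_{0,2}=B$ be the fundamental bidifferential of the compactified curve with zero periods on $\Lambda$. Let $p\mapsto\bar p$ be the local involution preserving $x$ at a zero $o$ of $dx$. Topological recursion [EO1] defines
$$W_{g,n+1}(p_0,J)=\sum_o\operatorname*{Res}_{p=o}\mathcal K(p_0,p)\Big[W_{g-1,n+2}(p,\bar p,J)+{\sum}'W_{g_1,|J_1|+1}(p,J_1)W_{g_2,|J_2|+1}(\bar p,J_2)\Big],$$
$$\mathcal K(p_0,p)=\frac{\frac12\int_{\bar p}^pB(p_0,\cdot)}{(y(p)-y(\bar p))\,dx(p)}.$$
The primed sum runs over $g_1+g_2=g$ and $J_1\sqcup J_2=J$, omitting terms with a factor $W_{0,1}$. For $g\ge1$, the form $W_{g,1}(p)+W_{g,1}(\bar p)$ is holomorphic at $o$.

Let $\partial$ be a constant vector field in the coordinates $\log w$. Put $\theta=(\partial y)\,dx$, with the derivative taken at fixed $x$.

**Remodeling theorem** [EO2, FLZ]. For generic $f$, the series $F_g$ converges near the large radius limit. There, up to additive constants,
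$$\begin{aligned}
F_g&=\frac{(-1)^{g-1}}{2-2g}\sum_o\operatorname*{Res}_o\Big(\int y\,dx\Big)W_{g,1}\qquad(g\ge2),\\
\partial F_1&=\sum_o\operatorname*{Res}_o\Big(\int\theta\Big)W_{1,1},\qquad\quad
\partial^3F_0=\sum_o\operatorname*{Res}_o\frac{\theta^3}{dx\,dy}.
\end{aligned}\tag{4}$$

The integrals are local primitives. The cases $g=0,1$ are written using the variational formulas of [EO1]. Sign conventions vary in the literature; those in (4) can be checked on the resolved conifold.

We also need the *Gaussian curve* [IKT]. It is $\mathbb P^1$ with involution $z\mapsto1/z$, with $B=dz\,dz'/(z-z')^2$, and with
$$y\,dx=-\tfrac t2(z-1/z)^2\,dz/z,\qquad\theta=\dot t\,dz/z.$$
For this curve the three right-hand sides of (4) are
$$\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)}\,t^{2-2g},\qquad-\frac{\dot t}{12\,t},\qquad-\frac{\dot t^{\,3}}t.\tag{5}$$

### Nodes

Suppose a curve has a node, and $dx\neq0$ on both branches. By Weierstrass preparation, nearby curves are locally given by
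$$x=x_0+\rho(z+1/z),\qquad y=m(x)+l(x)\,\rho(z-1/z).\tag{6}$$
Here $x_0$, $\rho^2$ and the holomorphic functions $m,l$ depend holomorphically on $P$, and $l(x_0)\ne0$. The *neck* is the annulus $|\rho|/r_0<|z|<r_0/|\rho|$, for a fixed small $r_0$. Its core $\delta$ is the vanishing cycle, and
$$t:=\frac1{2\pi i}\oint_\delta y\,dx=-2l(x_0)\rho^2\big(1+O(\rho^2)\big),\qquad\int_\delta\eta=\operatorname{Im}(2\pi i\,t).\tag{7}$$

The variation of $y\,dx$ in a direction $\dot P$ is $\theta=-\dot P\,dx/\partial_yP$. The corresponding variation of $\int_\gamma\eta$ is $\operatorname{Im}\int_\gamma\theta$, so periods of $\eta$ are pluriharmonic in $P$. At the nodal curve, $dt(\dot P)$ is the residue of $\theta$ at the node. This is a nonzero multiple of the value of $\dot P$ there.

## 3. Harnack curves have the largest amoebas

**Lemma 3.1.** Let $R$ be convex on $\mathbb R^2$, with $R-h_\Delta$ bounded and $\operatorname{MA}(R)\le\pi^{-2}\mathrm{Leb}$. If $P\in\mathcal P$ and $R_P\le R$ outside $\mathcal A_P$, then $R_P\le R$ everywhere.

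*Proof.* After multiplying $P$ by a monomial and a constant, and changing $R$ accordingly, we may assume $0\in A^\circ$ and $R\ge0$. The Legendre transform of $R$ is bounded on $\Delta$, so $R(\xi)=\sup_{m\in\Delta}(m\cdot\xi+b_m)$ with $|b_m|\le C$. For $\lambda>1$ put
$$R^\lambda(\xi)=\lambda^2R(\xi/\lambda)+C(\lambda-1).$$
Then $R^\lambda(\xi)\ge\lambda R(\xi/\lambda)+C(\lambda-1)\ge R(\xi)$, and $\operatorname{MA}(R^\lambda)\le\pi^{-2}\mathrm{Leb}$. Also $R^\lambda-R_P=(\lambda-1)h_\Delta+O(1)$ tends to $+\infty$ at infinity.

So the open set $\{R_P>R^\lambda\}$ is bounded and lies in $\mathcal A_P$. On it, $\operatorname{MA}(R_P)\ge\operatorname{MA}(R^\lambda)$ by (A3), and the two functions agree on its boundary. By the comparison principle [Gu, Theorem 1.4.6], the set is empty. Now let $\lambda\downarrow1$. ∎

In particular, for any Harnack $H$ and any $P\in\mathcal P$,
$$R_P\le R_H+\max_\alpha\big(c_\alpha(P)-c_\alpha(H)\big).\tag{8}$$
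By (A1), a bound on $c(P)$ therefore bounds the coefficients of $P$. At the vertices of $\Delta$ we have $|a_\alpha|=e^{c_\alpha}$. Hence **$c:\mathcal P\to\mathbb R^A$ is proper.**

**Theorem 3.2.** Let $H$ be Harnack and let $c(P)=c(H)$. Then $\mathcal A_P\subset\mathcal A_H$. Moreover, $P$ is full or $P\in G\cdot H$.

*Proof.* Put $c=c(H)$. By (8), $\varphi_c\le R_P\le R_H$. So $E_\gamma(H)\subset E_\gamma(P)$ for all $\gamma\in A$, which proves the first claim.

Suppose $E_\alpha(P)=\emptyset$. Then $\alpha\in A^\circ$ and $E_\alpha(H)=\emptyset$. Let $\xi_0$ minimize $R_H-\alpha\cdot\xi$. Since $R_H$ is $C^1$ with gradient $\alpha$ at $\xi_0$, this point is not in the closure of any $E_\gamma(H)$. Thus $\xi_0\in\operatorname{int}\mathcal A_H$. Also $R_P(\xi_0)=R_H(\xi_0)$.

On $\operatorname{int}\mathcal A_H$ the function $R_H$ is smooth with Hessian determinant $\pi^{-2}$, so its gradient is injective there. Remove from $\operatorname{int}\mathcal A_H$ the finitely many points where $\nabla R_H$ equals some $\gamma$ with $E_\gamma(P)\ne\emptyset$. The remaining set $D$ is connected and contains $\xi_0$.

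We claim that $\{R_P=R_H\}\cap D$ is open. At a point $\xi$ of this set, every subgradient of $R_P$ is a subgradient of $R_H$, and so equals $\nabla R_H(\xi)$. Therefore $\xi$ is not in the closure of any $E_\gamma(P)$, and a neighbourhood of $\xi$ lies in $\mathcal A_P$.

On that neighbourhood, (A3) gives $\det D^2R_P\ge\pi^{-2}$ almost everywhere. Let $(a^{ij})=(D^2R_H)^{-1}$. The arithmetic–geometric mean inequality gives, almost everywhere,
$$a^{ij}\partial_{ij}R_P\ge2=a^{ij}\partial_{ij}R_H.$$
The singular part of $D^2R_P$ is nonnegative, so $a^{ij}\partial_{ij}(R_P-R_H)\ge0$ as a distribution. The Lipschitz function $R_P-R_H$ has a maximum at $\xi$. By the strong maximum principle [GT, Theorem 8.19], it vanishes near $\xi$. This proves the claim.

Hence $R_P=R_H$ on $D$. Equality also holds off $\mathcal A_H$, and so everywhere by continuity. By (H1), $P$ is a $G$-translate of a Harnack $H'$ with $R_{H'}=R_H$. By the gradient formula in (H2), a sheet of $C_{H'}$ is an $(S^1)^2$-translate of a sheet of $C_H$. Irreducibility gives $P\in G\cdot H$. ∎

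## 4. Inverting the mirror map

Call $w\in(\mathbb C^*)^A$ *good* if $\log|w|\in K$ and every sequence of full polynomials with $\Phi(P_n)\to w$ has a subsequence converging to a full polynomial. A diagonal argument shows that the good points form an open set. The map $\Phi$ is proper over this set.

By Theorem 3.2 and the properness of $c$, every $w$ with $\log|w|\in\Omega$ is good. By (L1) and (L3), $K_r\subset\Omega$ for large $r$. Let $\mathcal W$ be the connected component of the good set containing $\{\log|w|\in K_r\}$.

**Proposition 4.1.** The map $\Phi:\Phi^{-1}(\mathcal W)\to\mathcal W$ is biholomorphic.

*Proof.* It is a proper holomorphic map between manifolds of equal dimension. Its fibres are compact analytic subsets of an open set in $\mathbb C^A$, so they are finite. Each component of the source is therefore a finite branched cover of $\mathcal W$. It suffices to show that $w$ has only one preimage when $c=\log|w|\in K_r$ and $r$ is very large.

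Let $P$ be a preimage. Apply (8) to the Harnack polynomial with the same $c$ given by (L1) and (L3). This gives $R_P\le\varphi_c+\log(2|A|)$. By (A1), $|a_\alpha|\le C'e^{c_\alpha}$, with $C'$ depending only on $\Delta$.

Now evaluate $\varphi_c\le R_P\le\log\sum|a_\gamma|e^{\gamma\cdot\xi}$ at a point where the $\alpha$-term of $\varphi_c$ dominates by a large margin. This gives $|a_\alpha|\ge\frac12e^{c_\alpha}$. So $\log|a|$ is within a bounded distance of $c$, and $P$ lies in the region where $\Phi$ is injective by (L1). ∎

Write $w\mapsto P_w$ for the inverse. By uniqueness, $P_w$ is real when $w$ is real. Fix $\omega\in K$, and put $H_s=P_{\epsilon e^{s\omega}}$ whenever $\epsilon e^{s\omega}\in\mathcal W$.

**Proposition 4.2.** There is $s_c>0$ with the following properties.

1. $H_s$ is defined, smooth and Harnack for all real $s>s_c$.
2. Along some sequence $s_n\downarrow s_c$, $H_{s_n}$ converges to a singular Harnack polynomial $H_*$.
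3. $s\omega\notin\Omega$ for $s\le s_c$.

*Proof.* Property 1 holds for large $s$. Let $s_c\ge0$ be the least number for which it holds on $(s_c,\infty)$. By properness of $c$, there is a subsequential limit $H_*\in\mathcal P$ with $c(H_*)=s_c\omega$. It satisfies $\operatorname{MA}(R_{H_*})\le\pi^{-2}\mathrm{Leb}$.

Suppose $s_c=0$. Then $R_{H_*}\ge h_\Delta$. For $\alpha\in A^\circ$, the function $R_{H_*}-\alpha\cdot\xi$ has minimum $0$, which can only be attained at $\xi=0$. So the subdifferential of $R_{H_*}$ at $0$ contains $\Delta$. This gives an atom of $\operatorname{MA}(R_{H_*})$, a contradiction. Thus $s_c>0$ and $H_*$ is Harnack.

If $H_*$ were smooth, $\epsilon e^{s_c\omega}$ would be good, hence in $\mathcal W$. By (H3), property 1 would then extend below $s_c$. So $H_*$ is singular.

Finally, suppose $s\omega=c(H)$ with $H$ smooth and Harnack and $0<s\le s_c$. Put $\lambda=s_c/s\geq 1$ and $R(\xi)=\lambda R_H(\xi/\lambda)$. Lemma 3.1 applies and gives $\varphi_{s_c\omega}\le R_{H_*}\le R$. The outer terms agree on each $\lambda E_\alpha(H)$. So $H_*$ is full, contradicting (H3). ∎

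It follows that $\Omega$ is the set of $c$ for which $P_{\epsilon e^c}$ is defined, smooth and Harnack. Hence $\Omega$ is open. Any compact subset of $\Omega$ can be dilated within $\Omega$ into the convex set $K_r$. So $\Omega$ is connected and simply connected, and $\{\log|w|\in\Omega\}\subset\mathcal W$.

**Proposition 4.3.** If $\langle\omega,H_2(X,\mathbb Z)\rangle=\mathbb Z$ and $\vartheta\in\mathbb R\setminus2\pi\mathbb Z$, then $w=\epsilon e^{(s_c+i\vartheta)\omega}$ lies in $\mathcal W$.

*Proof.* We first show that $\Phi(P_n)$ has the same limit for all sequences of full polynomials $P_n\to H_*$. The moduli converge because $c$ is continuous. It remains to treat $\arg\Phi_\alpha$ when $E_\alpha(H_*)=\emptyset$.

Choose $\xi_n\in E_\alpha(P_n)$. These points minimize $R_{P_n}-\alpha\cdot\xi$. They converge to the minimizer $\xi_*$ for $H_*$, which is unique because it lies in $\operatorname{int}\mathcal A_{H_*}$.

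By (H2), $H_*$ has finitely many zeros on the torus over $\xi_*$, and their complement is connected. Normalize the continuous arguments of $P_n/Z^\alpha$ on the tori over $\xi_n$ at a base point. They converge pointwise off these zeros, and the limit modulo $2\pi$ does not depend on the sequence. They are uniformly bounded, because the argument of a polynomial of bounded degree has bounded variation on each coordinate circle. By dominated convergence their means converge. Taking $P_n=H_{s_n}$ identifies the common limit of $\Phi(P_n)$ as $\epsilon e^{s_c\omega}$.

Now let $P_n$ be full with $\Phi(P_n)\to w$. A subsequence converges to some $P$ with $c(P)=c(H_*)$. If $P$ is not full, then $P\in G\cdot H_*$ by Theorem 3.2. The first step then gives $w^\beta=(\epsilon e^{s_c\omega})^\beta$ for all $\beta\in H_2(X,\mathbb Z)$. This forces $\vartheta\in2\pi\mathbb Z$, a contradiction.

So $w$ is good. It lies in the closure of $\mathcal W$, hence in $\mathcal W$. ∎

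## 5. Smoothness and convergence

A full polynomial could a priori be singular. We exclude this by monodromy.

Let $\mathcal D\subset\mathcal W$ be the set where $P_w$ is singular. It is the zero set of the $A$-discriminant of $P_w$. A general point of the $A$-discriminant corresponds to a curve with a single node [GKZ, Chapters 1 and 9]. Over the connected set $\mathcal W\setminus\mathcal D$ the curves form a fibre bundle. We transport $\Lambda$ along paths from large radius, and (2) persists by real analyticity.

**Proposition 5.1.** Let $c\in K$ and $\vartheta\in\mathbb R^A$. Suppose $w_\lambda=e^{\lambda c+i\vartheta}\in\mathcal W$ for all $\lambda\ge1$. Then $w_1\notin\mathcal D$.

*Proof.* Suppose otherwise. Let $\mathcal D'$ be a local irreducible component of $\mathcal D$ at $w_1$, and let $w'$ be a general point of $\mathcal D'$. Transport $\Lambda$ to a point near $w'$, and let $\delta$ be the vanishing cycle.

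By (2), the period of $\eta$ on any $\gamma\in\Lambda$ is a linear function of $\log|w|$. So it has no monodromy around $\mathcal D$. The Picard–Lefschetz formula gives $(\gamma\cdot\delta)\int_\delta\eta\equiv0$. By (7), $\int_\delta\eta\not\equiv0$. Hence $\delta\in\Lambda^\perp=\Lambda$, that is, $\delta=\gamma(n)$ with $n\ne0$.

By (2) and (7), $n\cdot\log|w|$ vanishes on $\mathcal D'$ near $w'$. So the holomorphic function $n\cdot\log w$ is an imaginary constant on $\mathcal D'$. Thus $n\cdot c=0$, and $\mathcal D'$ is the germ at $w_1$ of a level set of $n\cdot\log w$.

It follows that $w_\lambda\in\mathcal D$ for $\lambda$ near $1$. By analyticity of the discriminant, this holds for all $\lambda\ge1$. For large $\lambda$ it contradicts (L2). ∎

**Lemma 5.2.** $F_g$ continues analytically along every path in $\mathcal W\setminus\mathcal D$ starting at large radius. Formula (4) holds for the continuation wherever $f$ is admissible.

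*Proof.* Work on the universal cover. For each generic $f$, the right-hand sides of (4) are holomorphic off the proper analytic subset where $f$ is inadmissible. For two choices of $f$, they differ by a constant near large radius, hence wherever both are defined. Every point has an admissible generic $f$, so after adjusting constants these functions glue. For $g=0,1$, integrate the resulting derivatives. ∎

**Convergence in Theorem A.** By Proposition 5.1, the domain $\{\log|w|\in\Omega\}$ misses $\mathcal D$. So $F_g$ extends holomorphically to the simply connected tube $\Omega+i\mathbb R^A$ in the coordinates $\log w$. The extension is $2\pi i\mathbb Z^A$-periodic, because this holds at large radius.

A holomorphic function on a connected Reinhardt domain has an absolutely convergent Laurent series there. By uniqueness, this is the series $\sum N_{g,\beta}w^\beta$. ∎

## 6. The mirror map at the critical point

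Let $I=\{\alpha:E_\alpha(H_*)=\emptyset\}$. By (H3), $H_*$ has $|I|$ nodes. For large $n$, the curve of $H_{s_n}$ has one small oval near each node, and these are the ovals $O_\alpha$, $\alpha\in I$. Fix such an $n$, label the nodes accordingly, and transport $\Lambda$ along the real ray to $H_{s_n}$. The vanishing cycles are $\delta_\alpha=O_\alpha$, and (3) still holds.

For $P$ near $H_*$ define the holomorphic functions
$$\mathfrak a_\alpha=2\pi i\,t_\alpha\quad(\alpha\in I),\qquad b_\gamma=\log(\epsilon_\gamma\Phi_\gamma)\quad(\gamma\notin I).$$
Orient $\delta_\alpha$ so that $\mathfrak a_\alpha$ is the area enclosed by the $\operatorname{Log}$-image of the small oval, when that oval exists. For real $P$ these functions are real and $b_\gamma=c_\gamma$. By the real Morse lemma, the oval exists exactly when $\mathfrak a_\alpha>0$.

**Lemma 6.1.** The functions $(\mathfrak a,b)$ are local coordinates at $H_*$.

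*Proof.* Let $\dot P$ be annihilated by all their differentials. Its boundary coefficients vanish, and it vanishes at the nodes. So $\theta=-\dot P\,dx/\partial_yH_*$ is holomorphic on the compact normalization.

By (3), the classes $\gamma(n)$ with $n|_I=0$ are exactly the classes in $\Lambda$ orthogonal to all $\delta_\alpha$. They have representatives avoiding the necks, so (2) holds for them on a full neighbourhood of $H_*$. Differentiating (2) along $\dot P$ and $i\dot P$ gives $\int_{\gamma(n)}\theta=0$.

The image of these classes in the homology of the normalization is the symplectic reduction of $\Lambda$, so it is Lagrangian. By Riemann's bilinear relations, $\theta=0$. Thus $H_*$ divides $\dot P$. Since $\dot P$ is supported on $A^\circ$, it is zero. ∎

Work in a small polydisc in these coordinates, centred at $(0,b_*)$, enlarging $n$ if necessary. By (H3), the real region $\mathcal O=\{\text{all }\mathfrak a_\alpha>0\}$ consists of smooth Harnack polynomials. It is connected, so $\Phi$ has signs $\epsilon$ on it.

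**Lemma 6.2.** There are signs $\sigma_\alpha$ and holomorphic functions $h_\alpha$ on the polydisc, real at real points, such that on $\mathcal O$
$$c_\alpha=\frac{\sigma_\alpha}{4\pi^2}\,\mathfrak a_\alpha\log\frac1{\mathfrak a_\alpha}+h_\alpha(\mathfrak a,b)\qquad(\alpha\in I).\tag{9}$$

*Proof.* Let $\alpha_0$ be a vertex of $\Delta$. Use (2) to write $c_\alpha-c_{\alpha_0}$ as a period of $\eta$, and continue it over $\{\prod\mathfrak a_{\alpha'}\ne0\}$.

By (3), (7) and Picard–Lefschetz, the continuation changes by $\pm\frac1{2\pi}\operatorname{Im}\mathfrak a_\alpha$ around $\mathfrak a_\alpha=0$. It is unchanged around the other divisors. For a suitable sign $\sigma_\alpha$, the pluriharmonic function
$$c_\alpha-\frac{\sigma_\alpha}{4\pi^2}\operatorname{Re}\Big(\mathfrak a_\alpha\log\frac1{\mathfrak a_\alpha}\Big)$$
is therefore single-valued.

It is also bounded. Indeed, by (6), the cycle can be kept in a compact subset of $(\mathbb C^*)^2$, with bounded length, as long as the arguments of the $\mathfrak a_{\alpha'}$ stay bounded. So the function extends to the polydisc, where it is the real part of a holomorphic function $h_\alpha$. Averaging $h_\alpha$ with its Schwarz reflection makes it real at real points. ∎

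Put $\psi_\alpha(b)=h_\alpha(0,b)$. By continuity of $c$, for real $b$ this is the value of $c_\alpha$ at the nodal polynomial $H(b)$ with coordinates $(0,b)$. Define
$$\mu_{\alpha\gamma}=\frac{\partial\psi_\alpha}{\partial b_\gamma}(b_*),\qquad\nu_\alpha=\omega_\alpha-\sum_{\gamma\notin I}\mu_{\alpha\gamma}\,\omega_\gamma.\tag{10}$$

**Lemma 6.3.** $\nu_\alpha>0$.

*Proof.* $H(b)$ is a limit of points of $\mathcal O$, so it is Harnack. It has $|I|$ nodes, so its nonempty $E_\gamma$ are exactly those with $\gamma\notin I$. If $b\le b'$ componentwise, Lemma 3.1 gives $R_{H(b)}\le R_{H(b')}$. Hence $\psi_\alpha(b)\le\psi_\alpha(b')$, and $\mu_{\alpha\gamma}\ge0$.

For a real affine function $\chi$, the rescaling $a_\gamma\mapsto e^{\chi(\gamma)}a_\gamma$ preserves nodes and adds $\chi$ to $c$. Therefore $\sum_\gamma\mu_{\alpha\gamma}\chi(\gamma)=\chi(\alpha)$. That is, $(\mu_{\alpha\gamma})_\gamma$ is a probability measure on $A\setminus I$ with barycentre $\alpha$.

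Since $\omega\in K$, there is an affine $\chi$ with $\chi(\alpha)=\omega_\alpha$ and $\chi(\gamma)>\omega_\gamma$ for all $\gamma\ne\alpha$. Then $\nu_\alpha=\sum_\gamma\mu_{\alpha\gamma}(\chi(\gamma)-\omega_\gamma)>0$. ∎

**Proposition 6.4.** Put $u=s-s_c$ and $L=\log(1/u)$. The family $H_{s_c+u}$ continues holomorphically, through smooth polynomials, to small $u$ with $|\arg u|<\pi$. As $u\to0$ with $|\arg u|\le3\pi/4$, it tends to $H_*$ with bounded derivative, and
$$t_\alpha\sim-2\pi i\,\nu_\alpha\frac uL,\qquad\frac{dt_\alpha}{du}\sim-\frac{2\pi i\,\nu_\alpha}L.\tag{11}$$

*Proof.* On $\mathcal O$, the condition $c=(s_c+u)\omega$ says that $b=b_*+u\,\omega|_{A\setminus I}$ and, by (9), that
$$\frac{\sigma_\alpha}{4\pi^2}\mathfrak a_\alpha\log\frac1{\mathfrak a_\alpha}=\nu_\alpha u+O\big(|u|^2+\|\mathfrak a\|\big).\tag{12}$$
The error term is holomorphic in $(u,\mathfrak a)$.

The tail of the sequence $H_{s_n}$ lies in $\mathcal O$ and satisfies (12). The equation for the largest $\mathfrak a_\alpha$ gives $\|\mathfrak a\|=o(u)$ along this sequence. Since $\nu_\alpha>0$, every $\sigma_\alpha$ equals $+1$.

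For complex $u$, substitute $\mathfrak a_\alpha=4\pi^2\nu_\alpha uv_\alpha/L$ and divide (12) by $\nu_\alpha u$. The system becomes $v_\alpha=1+\mathcal E_\alpha(v,u)$. Here $\mathcal E$ is holomorphic and $O(\log|L|/|L|)$, uniformly for $|v_\alpha-1|\le\frac12$.

Cauchy's estimates and the contraction principle give a solution $v(u)\to(1,\dots,1)$. It is holomorphic in the slit disc and real for $u>0$. For $u>0$ the corresponding polynomial lies in $\mathcal O$ and has $\Phi=\epsilon e^{(s_c+u)\omega}$. So it equals $H_{s_c+u}$ by Proposition 4.1. The derivative estimates follow from Cauchy's formula on the smaller sector. ∎

## 7. The singularity of $F_g$

The vanishing cycles at $H_*$ do not lie in $\Lambda$, and there may be several of them. So the gap theorem of [CCFZ] does not apply directly. We use the scaling argument for singular limits from [EO1], with an estimate that is uniform in the normalization of $B$.

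For a plane domain, let $k(z)=\sup|\phi(z)|^2/\|\phi\|_{L^2}^2$, taken over holomorphic $\phi\neq0$, be its Bergman density.

**Lemma 7.1.** Let $B$ be the fundamental bidifferential of a compact Riemann surface, for any marking. Let $D_1,\dots,D_m$ be coordinate discs or annuli with disjoint closures, whose coordinates extend past the closures. Put $B^0=dz\,dz'/(z-z')^2$ on each $D_j\times D_j$, and $B^0=0$ on the other products. Then
$$\left|\frac{B-B^0}{dz\,dz'}\right|\le3\pi\sqrt{k(z)k(z')}.$$

*Proof.* Let $v_j$ be the normalized holomorphic differentials and $\Pi$ the period matrix. Then
$$B=B^S+\pi\sum_{j,j'}(\operatorname{Im}\Pi)^{-1}_{jj'}\,v_j\otimes v_{j'},$$
where $B^S$ is the Schiffer kernel [Fa].

The principal value operator with kernel $-B^S/\pi$ sends a $(0,1)$-form with Hodge decomposition $\bar\partial\phi+\bar v$ to $\partial\phi$. It is an $L^2$-contraction, since $\|\partial\phi\|=\|\bar\partial\phi\|$. The same holds for $B^0/\pi$, by the planar case. The Gram matrix of the $v_j$ is $\operatorname{Im}\Pi$, so the finite-rank term has norm at most $\pi$.

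Thus $B-B^0$, which is holomorphic on the closures, defines a bilinear form of norm at most $3\pi$ on $L^2(\bigsqcup D_j)$. Evaluate this form on the conjugates of the reproducing kernels at $z$ and $z'$. ∎

On the annulus $1/M<|z|<M$, the orthogonal basis of monomials gives $k=O(1/\log M)$ as $M\to\infty$, uniformly on compact subsets of $\mathbb C^*$.

**Proposition 7.2.** The function $\mathcal F_g(u)=F_g(\epsilon e^{(s_c+u)\omega})$ continues to small $u$ with $|\arg u|\le3\pi/4$. As $u\to0$ in this sector,
$$\mathcal F_0'''\sim\frac{S_0}{uL^2},\qquad\mathcal F_1'\sim-\frac{S_1}{12u},\qquad\mathcal F_g\sim\frac{B_{2g}\,S_g}{2g(2g-2)}\Big(\frac Lu\Big)^{2g-2}\quad(g\ge2).$$

*Proof.* Choose a generic $f$ that is admissible for the normalization of $C_{H_*}$, with $dx\ne0$ at the preimages of the nodes. On nearby smooth curves the zeros of $dx$ are simple. They are the points $z=\pm1$ in each neck (6), together with *regular* zeros that stay away from the nodes. By Lemma 5.2 and Proposition 6.4, formula (4) gives the continuation.

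*Step 1: the bidifferential.* As charts, use the necks with coordinate $z$, and discs of fixed radius in the coordinate $\sqrt{x-x(o)}$ at the regular zeros. Lemma 7.1 shows that $B-B^0$ is bounded on compact subsets of the charts. It tends to zero there if at least one argument is in a neck.

*Step 2: the recursion.* Put $\tau=u/L$. By (11), each $t_\alpha/\tau$ has a nonzero limit. By (6) and (7), on compact subsets of neck $\alpha$,
$$(y-m(x))\,dx=-\tfrac12t_\alpha(z-1/z)^2\frac{dz}z\,(1+o(1)).\tag{13}$$

The forms $\widehat W_{g,n}=\tau^{2g-2+n}W_{g,n}$ satisfy the recursion with kernel $\tau\mathcal K$. Write the residues as integrals over fixed small nested contours; finitely many are needed for each $(g,n)$. By Step 1 and (13), $\tau\mathcal K(p_0,p)$ tends to the Gaussian kernel with parameter $\lim t_\alpha/\tau$ when both points are in neck $\alpha$. It tends to zero in all other cases.

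Induction on $2g-2+n>0$ gives the same alternative for $\widehat W_{g,n}$, locally uniformly away from the zeros of $dx$. It tends to the Gaussian differential when all its arguments are in one neck, and to zero otherwise.

*Step 3: genus $g\ge2$.* At a regular zero $o$, only the term of the recursion at $o$ contributes to the pole of $W_{g,1}$. There $\mathcal K$ is bounded on the contours, and the bracket is $o(\tau^{2-2g})$ by Step 2. So the regular zeros contribute $o(\tau^{2-2g})$ to (4).

In a neck, $\int m(x)\,dx$ is invariant under the involution, so it contributes nothing to the residue. By (13), Step 2 and (5),
$$\mathcal F_g=\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)}\sum_{\alpha\in I}t_\alpha^{2-2g}+o(\tau^{2-2g}).$$
Now substitute (11).

*Step 4: genus $0$ and $1$.* Let a dot denote $d/du$, and put $P=H_{s_c+u}$. Since $\dot P$ is bounded, $\theta=-\dot P\,dx/\partial_yP$ is bounded on the regular discs. So is the polar part of $W_{1,1}$. The regular zeros therefore contribute $O(1)$.

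On neck $\alpha$, formula (6) shows that $dx/\partial_yP$ is a bounded multiple of $dz/z$. So $\theta=q(z)\,dz/z$, with $q$ holomorphic and uniformly bounded on the whole neck. The constant Laurent coefficient of $q$ is $\dot t_\alpha$. Cauchy's estimates give $q=\dot t_\alpha+O(|\rho|)$ on compact sets, and $|\rho|=O(|\tau|^{1/2})=o(|\dot t_\alpha|)$.

By Step 2, (6) and (5), the neck contributes $-(1+o(1))\,\dot t_\alpha/(12t_\alpha)$ to $\mathcal F_1'$, and $-(1+o(1))\,\dot t_\alpha^{\,3}/t_\alpha$ to $\mathcal F_0'''$. Substitute (11). ∎

## 8. Proofs of the main results

**Proof of Theorem A.** The statement about $\Omega$ is Proposition 4.2, and convergence was proved in Section 5. If the series converged for some $s<s_c$, then $\mathcal F_g$ would be holomorphic at $u=0$. This contradicts Proposition 7.2. ∎

**Proof of Theorem B.** Put $\zeta=e^{-u}$. Then
$$\mathcal F_g=\sum_{d\ge1}\Big(e^{-s_cd}\sum_{\langle\omega,\beta\rangle=d}\epsilon^\beta N_{g,\beta}\Big)\zeta^d$$
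converges for $|\zeta|<1$. By Propositions 4.3 and 5.1 and Lemma 5.2, it extends across every point of the unit circle other than $1$. By Proposition 7.2, it extends to a sector of opening greater than $\pi$ at $1$.

These are the hypotheses of the Flajolet–Odlyzko transfer theorem [FS, Chapter VI]. It says that such a function, if asymptotic to $u^{-a}L^b$ with $a>0$, has coefficients asymptotic to $d^{a-1}(\log d)^b/\Gamma(a)$. Apply it to $\mathcal F_0'''$, to $\mathcal F_1'$, and to $\mathcal F_g$ for $g\ge2$. Each derivative multiplies the $d$-th coefficient by $-d$. The resulting constants are
$$-S_0,\qquad\frac{S_1}{12},\qquad\frac{B_{2g}\,S_g}{2g\,(2g-2)!}.$$
Each of these equals $(2g-1)B_{2g}S_g/(2g)!$.

Inverting the Gopakumar–Vafa formula gives
$$n_{g,\beta}=\sum_{h\le g}C_{gh}\sum_{k\mid\beta}\mu(k)\,k^{2h-3}N_{h,\beta/k},$$
where $\mu$ is the Möbius function and the $C_{gh}$ are universal constants with $C_{gg}=1$. Multiply by $\epsilon^\beta$ and sum over $\langle\omega,\beta\rangle=d$. The terms with $k=1$ and $h<g$ are of lower order by what we have just proved. By Theorem A at $s=\frac32s_c$, the terms with $k\ge2$ are bounded by a polynomial in $d$ times $e^{3s_cd/4}$. ∎

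**Proof of Corollary C.** We treat the canonical bundle of any smooth toric del Pezzo surface. Let $\iota$ be its Fano index, and let $\Delta$ be the convex hull of the primitive ray generators. Take $\omega=1/\iota$ at the origin and $\omega=0$ at the vertices, so that $\iota\omega$ is the anticanonical class. Then $I=\{0\}$, and (10) gives $\nu_0=1/\iota$.

Up to an element of $G$, the signs $\epsilon$ are $-1$ at the origin and $+1$ at the vertices. Hence $\epsilon^\beta=(-1)^{\iota d}$, and we may write $H_s=M(Z)-a(s)$. Here $M$ is the sum of the vertex monomials, and $a(s)\to+\infty$ as $s\to\infty$.

Let $a_*=M(Z_*)$ be the minimum of $M$ on $\mathbb R_{>0}^2$. The curve $M=a$ has a compact oval for every $a>a_*$, and is singular for $a=a_*$. So $H_*=M-a_*$. The point $\operatorname{Log}Z_*$ lies in $E_0(H_s)$ for all $s>s_c$. By continuity,
$$s_c=\iota\,R_{M-a_*}(\operatorname{Log}Z_*).$$

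For $\mathbb P^2$ we have $\iota=3$, $M=Z_1+Z_2+(Z_1Z_2)^{-1}$, $a_*=3$ and $Z_*=(1,1)$. The substitution $Z=(U^2/V,V^2/U)$ preserves Mahler measure. It turns $M-3$ into
$$\frac{1+U^3+V^3-3UV}{UV}=\frac1{UV}\prod_{\zeta^3=1}(1+\zeta U+\zeta^2V).$$
Hence $s_c=9\,\mathrm m(1+U+V)$, and Theorem B gives the corollary. ∎
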